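\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\title{Crossing Symmetry of Feynman Integrals}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Crossing symmetry asserts that the scattering amplitudes of different channels are analytic continuations of one another on the mass shell. We prove it for Feynman graphs with any number of loops and legs, planar or not, in two cases: (1) when one external mass avoids a finite set, the other masses being arbitrary and possibly zero, and (2) when the legs are stable, have equal mass, and no edge is lighter. For massive graphs with stable legs, we also determine the result of exchanging two particles by a large complex boost. This proves the two-particle crossing equation of Caron-Huot, Giroux, Hannesdottir and Mizera for these graphs, at generic spectator momenta. The appendix treats the cut diagrams that enter this equation.
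\end{abstract}

\section{Introduction}

Feynman integrals have been studied as functions of complex kinematic variables since the 1950s; the classical theory can be found in \cite{ELOP,Nakanishi}. Our object is the family of Euler integrals
\begin{equation}\label{eq:I}
I(s)\,=\,\int_\Delta \alpha_1^{\nu_1-1}\cdots\alpha_E^{\nu_E-1}\;U(\alpha)^{\beta}\,\bigl(F(\alpha;s)-i0\bigr)^{\kappa}\,d\alpha
\end{equation}
attached to a connected graph $G$ with $E$ edges and $n\geq4$ legs. Here $\Delta$ is the simplex $\{\alpha_e>0,\ \sum\alpha_e=1\}$, and $U,F$ are the Symanzik polynomials. The coefficients of $F$ depend on the masses $m_e$ of the edges and on the vector $s$ of scalar products of the external momenta. Fixing the masses $M_i$ of the legs confines $s$ to an affine subspace, the \emph{mass shell}. Its real locus contains disjoint physical regions, or \emph{channels}, which differ in the set of incoming legs. The prescription $-i0$ defines $I$ in each channel. \emph{Crossing symmetry}, which goes back to \cite{GGT}, asks whether these functions are related by analytic continuation inside the complex mass shell.

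The Euler discriminant was proposed in \cite{FMT} as a description of the singularities of such integrals. Fevola and Matsubara-Heo \cite{FM} identified it with the singular locus of the Gauss--Manin system in codimension one, and completely for hyperplane arrangements. The general case is treated in \cite{MH}. These results say where \emph{some} branch is singular. Crossing is the next question, since it asks how the \emph{physical} branches are connected around that locus.

In axiomatic field theory with a mass gap, crossing was proved for four particles by Bros, Epstein and Glaser \cite{BEG}, and for $2\to3$ processes by Bros \cite{Bros}. In perturbation theory, Mizera proved it for planar graphs, between channels compatible with their cyclic order \cite{MizPlanar}. He also proved it for all graphs whose internal masses exceed the external ones by a factor of order $\sqrt n$ \cite{MizBounds}. Some nonplanar classes are considered in \cite{Nonplanar}. We treat arbitrary graphs and arbitrary pairs of channels, for two kinds of mass assignments.
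\begin{enumerate}
\item[(1)] \emph{One external mass is generic.} Theorem~\ref{thm:generic} proves crossing for all but finitely many values of $M_n^2$. Massless edges and unstable legs are allowed, and one path serves a whole finite sum of graphs. If $M_n$ is the only nonzero mass, as in Higgs plus jets in massless QCD, there are no exceptional values (Corollary~\ref{cor:onemass}).
\item[(2)] \emph{The legs are stable, have equal mass $M$, and $m_e\geq M$.} Theorem~\ref{thm:equal} proves crossing graph by graph. This removes the factor $\sqrt n$ and covers every amputated graph of a theory with a single mass.
\end{enumerate}
In both cases the scalar products are treated as independent, as in \cite{MizBounds}. For $n\geq6$ the path may therefore leave four-dimensional kinematics.

There is also a canonical path, which stays in a fixed dimension: boost one incoming and one outgoing particle by a large factor $z$, and turn $z$ into $-z$ through the upper half-plane. Caron-Huot, Giroux, Hannesdottir and Mizera \cite{CGHM} conjectured that the result is an inclusive observable, according to the \emph{crossing equation}
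\begin{equation}\label{eq:conj}
\langle\mathrm{out}|\,b_2\,a_1^\dagger\,|\mathrm{in}\rangle\ \longrightarrow\ -\langle\mathrm{out}|\,a_1\,b_2^\dagger\,|\mathrm{in}\rangle .
\end{equation}
Here $a$ and $b$ annihilate particles in the far past and far future, and the two states contain the remaining particles, called \emph{spectators}. They proved \eqref{eq:conj} at tree level, tested it at one loop, and found a counterexample with a massless edge. Theorem~\ref{thm:crossing} proves \eqref{eq:conj} for every graph with massive edges and stable massive legs, at generic spectator momenta. The result is pointwise and yields a dispersion relation in $z$.

The outline of that proof, a retarded function combined with continuation in an external mass, is the one of \cite{BEG}; see also \cite[Section~2.2]{CGHM}. The new step is an estimate for the Landau equations which is uniform as $z\to\infty$. The principal $A$-determinant then carries analyticity from real $z$ to complex $z$. We do not settle crossing between arbitrary channels for all masses. In particular, the case of nonplanar graphs in which every mass vanishes remains open.

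\medskip
\noindent\textbf{Outline.} Section~\ref{sec:setup} fixes notation and recalls the role of the principal $A$-determinant. Section~\ref{sec:channels} proves the results in cases (1) and (2). Section~\ref{sec:landau} contains the uniform estimate, and Section~\ref{sec:crossing} derives the crossing equation from it. The Appendix defines both sides of \eqref{eq:conj} for a single graph.

\section{Feynman integrals and principal A-determinant}\label{sec:setup}

\subsection{Graphs and flows}

Let $G$ have $L$ loops and no self-loops, and orient its edges arbitrarily. Leg $i$ is attached at the vertex $v_i$ and carries the incoming momentum $p_i$, with $\sum p_i=0$. In light-cone coordinates, $p^2=p^+p^--|p^\perp|^2$. A \emph{flow} assigns vectors $k_e$ to the edges so that the net momentum leaving each vertex is the sum of the $p_i$ attached to it. Each spanning tree $T$ supports a unique flow $k^T$. Put
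\begin{equation}\label{eq:kirchhoff}
U=\sum_T\prod_{e\notin T}\alpha_e,\qquad w_T=\frac1U\prod_{e\notin T}\alpha_e,\qquad k=\sum_Tw_T\,k^T .
\end{equation}
By Kirchhoff's theorem, $k$ is the unique flow admitting positions $x_v$ such that $x_{v'}-x_v=\alpha_ek_e$ for every edge $e$ from $v$ to $v'$. We abbreviate $x_i=x_{v_i}$. The polynomial $F$ is defined by
\[
V\,:=\,\sum_e\alpha_e(k_e^2-m_e^2)\,=\,-F/U .
\]
Summation by parts and the stationarity of $k$ among flows give
\begin{equation}\label{eq:derivatives}
\frac{\partial V}{\partial\alpha_e}=k_e^2-m_e^2,\qquad \sum_e\alpha_ek_e^2=-\sum_ip_i\cdot x_i,\qquad d_pV=-2\sum_ix_i\cdot dp_i .
\end{equation}
Eliminating $p_n$, we can also write
\begin{equation}\label{eq:green}
V\,=\,\sum_{i,j<n}(p_i\cdot p_j)\,G_{ij}(\alpha)-\sum_em_e^2\alpha_e .
\end{equation}
Here $G_{ij}$ is the voltage between $v_j$ and $v_n$ when a unit current runs from $v_i$ to $v_n$ through the resistances $\alpha_e$. For positive $\alpha$, the maximum principle gives $0\leq G_{ij}\leq\sum\alpha_e$.

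For complex $\alpha$ we write $|\alpha|=\sum|\alpha_e|$, and we set $\eta_0=\pi/(4L+4)$. If $|\arg\alpha_e|\leq\eta_0$ for all $e$, then
\begin{equation}\label{eq:sector}
|U(\alpha)|\geq U(|\alpha_1|,\dots,|\alpha_E|)/\sqrt2,\qquad \sum_T|w_T|\leq\sqrt2 .
\end{equation}
Moreover, $\Im w_T\to0$ when all the arguments tend to zero. The same holds for every connected subgraph.

For a set $S$ of vertices, let $\partial S$ be the set of edges with exactly one end in $S$. Leg $i$ is \emph{stable} if $M_i<\sum_{e\in\partial S}m_e$ whenever leg $i$ is the only leg attached to $S$.

\subsection{Regularized integrals}

In dimension $D$, the Feynman integral with propagator powers $\nu_e$ is, up to Gamma factors and a constant, the case $\kappa=-\omega$, $\beta=\omega-D/2$ of \eqref{eq:I}, where $\omega=\sum\nu_e-LD/2$. We use the following classical result.

\begin{theorem}[\cite{Bernstein,KK}]\label{thm:bernstein}
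Let $H$ be an affine space of invariants, defined over $\R$, on which $F$ does not vanish identically. As a tempered distribution on $H_\R$, the integral \eqref{eq:I} extends meromorphically in $(\nu,\beta,\kappa)$ from the region of large real parts. Its Laurent coefficients, along any line of exponents not contained in the polar set, are holonomic.
\end{theorem}

We call these coefficients the \emph{regularized integrals} of $G$. If $F\equiv0$, they are zero by convention. An \emph{amplitude} is a finite sum of regularized integrals of graphs with the same legs, with coefficients polynomial in $s$. By holonomicity, an amplitude is real analytic on $H_\R\setminus\Sigma$ for some algebraic hypersurface $\Sigma\subset H$, and its germs continue along every path in $H\setminus\Sigma$. We call $\Sigma$ a \emph{singular hypersurface} of the amplitude.

\subsection{Principal A-determinant}

For Sections~\ref{sec:landau} and~\ref{sec:crossing} we let all coefficients vary. Let $A$ be the set of vectors $(1,u)$, where $\alpha^u$ is a monomial of $U\cdot(1+\sum\alpha_e)$. A point $y\in\C^A$ is a pair of forms $(U_y,F_y)$ of degrees $L$ and $L+1$. We denote by $y(p)$ the pair $(U,F)$ and by $y_\infty$ the pair $(0,U\sum\alpha_e)$. Thus $y(p)-i\delta y_\infty$ corresponds to replacing every $m_e^2$ by $m_e^2-i\delta$. Set
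\begin{equation}\label{eq:J}
J(y;\nu,D)\,=\,\int_{\R_{>0}^E}\alpha^\nu\,U_y^{-D/2}\,e^{-iF_y/U_y}\,\frac{d\alpha}{\alpha}.
\end{equation}
For a nonempty set $\gamma$ of edges with $L_\gamma$ loops, let $\omega_\gamma=\sum_{e\in\gamma}\nu_e-L_\gamma D/2$. Let $\cC$ be the region where all $\Re\omega_\gamma>0$, and put $\tilde J=J/\prod_\gamma\Gamma(\omega_\gamma)$.

Suppose that the coefficients of $U_y$ differ from $1$ by less than $1/4$. For large $\delta$, the integral at $y-i\delta y_\infty$ converges on $\cC$. Let $\cD$ be the set of such $y$ for which this germ continues along the ray down to $\delta=0$, jointly holomorphically with $(\nu,D)\in\cC$. The set $\cD$ is open, and $J$ is single-valued on $\cD\times\cC$. This is the physical branch.

Let $E_A$ be the principal $A$-determinant \cite[Chapter~10]{GKZ}. The next lemma combines the arguments of \cite{Speer} and \cite{BFP}.

\begin{lemma}\label{lem:gkz}
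At a point of $\cD$ where $E_A\neq0$, the germ of $\tilde J$ is entire in $(\nu,D)$. It continues, as an entire function of $(\nu,D)$, along every path in $\C^A\setminus\{E_A=0\}$.
\end{lemma}

\begin{proof}
Begin at a point with large $\delta$. In the sector $\alpha_1\leq\dots\leq\alpha_E$, substitute $\alpha_j=t_j\cdots t_E$. Then $U_y$ is a monomial in $t$ times a function without zeros on $[0,1]^{E-1}$. Also, $F_y/U_y$ is $t_E$ times a smooth function on this cube with negative imaginary part. Integration over $t_E$ gives $\Gamma(\omega)$. What remains is the integral of $\prod_{j<E}t_j^{\omega_{\{1,\dots,j\}}-1}$ against a smooth function which is entire in $(\nu,D)$. The other sectors are alike, so $\tilde J$ is entire.

Differentiation under the integral sign shows that $\tilde J$ solves the $A$-hypergeometric system with parameter $-(D/2,\nu)$. The principal symbols of its operators do not depend on the parameter, and they have a nonzero common root only over $\{E_A=0\}$. By the Nullstellensatz, all derivatives of $\tilde J$ of sufficiently high order are combinations of lower ones, with coefficients in $\C[y,E_A^{-1},\nu,D]$. Hence a finite vector of derivatives solves a linear differential equation, with entire parameters, along any path avoiding $\{E_A=0\}$. Finally, the ray defining a point of $\cD\setminus\{E_A=0\}$ can be perturbed to such a path.
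\end{proof}

\section{Crossing between arbitrary channels}\label{sec:channels}

\subsection{One generic mass}

Fix $M_1,\dots,M_{n-1}\geq0$ and $m_e\geq0$. The invariants $s_{ij}=2p_i\cdot p_j$, for $i<j<n$, are coordinates on $\C^N$, where $N=\binom{n-1}2$. The squared mass of the last leg is
\[
\lambda(s)\,=\,\sum_{i<n}M_i^2+\sum_{i<j<n}s_{ij},
\]
and the mass shells are the hyperplanes $H_{\lambda_0}=\{\lambda=\lambda_0\}$.

\begin{theorem}\label{thm:generic}
Let $\Sigma\subset\C^N$ be a singular hypersurface of an amplitude. For all but finitely many $\lambda_0\in\R$, we have $H_{\lambda_0}\not\subset\Sigma$, and the germs of the amplitude at any two real points of $H_{\lambda_0}\setminus\Sigma$ are related by continuation along a path in $H_{\lambda_0}\setminus\Sigma$. The exceptional values and the path depend only on $\Sigma$ and the endpoints.
\end{theorem}

\begin{proof}
Let $\mathcal T=\{\Im s_{ij}>0\text{ for all }i<j<n\}$. By \eqref{eq:green}, we have $\Im F\leq0$ on $\Delta\times\overline{\mathcal T}$. For exponents with large real parts, \eqref{eq:I} is therefore holomorphic on $\mathcal T$, and continuous with polynomial growth on its closure. Its Fourier transform is thus supported in an orthant. This support property survives continuation in the exponents, passage to Laurent coefficients, and multiplication by polynomials. So the amplitude is the boundary value of a single holomorphic function $f$ on $\mathcal T$. Near a real point outside $\Sigma$, its germ agrees with $f$ on $\mathcal T$.

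By \cite[Corollaire~5.1]{Verdier}, the map $\lambda:\C^N\setminus\Sigma\to\C$ is a locally trivial fibration with nonempty fibres outside a finite set. Take a real $\lambda_0$ outside this set, and a trivialization $h:(H_{\lambda_0}\setminus\Sigma)\times B\to\lambda^{-1}(B)\setminus\Sigma$ over a disc $B$ centred at $\lambda_0$, with $h(\cdot,\lambda_0)$ the identity. Let $s,s'$ be the two real points, and choose balls around them which miss $\Sigma$. Put $\lambda_1=\lambda_0+i\varepsilon$ with $\varepsilon>0$ small.

Inside $H_{\lambda_1}$ and the first ball, join $h(s,\lambda_1)$ to the point $s+i\frac\varepsilon N(1,\dots,1)$ of $\mathcal T$. Do the same for $s'$. The set $\mathcal T\cap H_{\lambda_1}$ is convex and open in $H_{\lambda_1}$, so it remains connected when $\Sigma$ is removed. Join the two new points inside it.

We obtain a path $\gamma$ in $H_{\lambda_1}\setminus\Sigma$ from $h(s,\lambda_1)$ to $h(s',\lambda_1)$. It carries the germ of the first ball to $f$, and then to the germ of the second ball. Sliding $\gamma$ with $h$ from $\lambda_1$ to $\lambda_0$ is a homotopy in $\C^N\setminus\Sigma$ whose endpoints stay in the two balls. It ends with the required path.
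\end{proof}

\begin{corollary}\label{cor:onemass}
If all edges and the first $n-1$ legs are massless, then crossing between any two channels holds for every real $\lambda_0\neq0$, at generic real points.
\end{corollary}

\begin{proof}
For $t>0$ we have $I(ts)=t^\kappa I(s)$. Hence a rescaled regularized integral is a linear combination of finitely many Laurent coefficients of $I$, taken from a list independent of $t$. Choose $\Sigma$ to serve all these coefficients, for all graphs in the amplitude. Apply Theorem~\ref{thm:generic} at one value of each sign, and rescale the path.
\end{proof}

\subsection{Equal masses}

Now let $H$ be the mass shell $p_1^2=\dots=p_n^2=M^2>0$. As in \cite{MizBounds}, we connect the channels through a real point at which $F$ is positive. The difference is that we adapt this point to the graph.

\begin{lemma}\label{lem:euclid}
Suppose that all legs are stable and $m_e\geq M$ for all $e$. Then there are $s_0\in H_\R$ and $c>0$ such that $V(\alpha;s_0)\leq-c$ on $\Delta$.
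\end{lemma}

\begin{proof}
We first claim that a tree with at least two legs carries a flow of vectors in the Euclidean plane $\C$, of length $M$ on each leg and at most $M$ on each edge. Assign zero to the edges that separate no legs, and delete them. Suppress bivalent vertices and split the others, so that the tree becomes trivalent, legs included. Start with a vector of length $M$ on one leg. At each vertex, divide the arriving vector $u$ into $e^{i\pi/3}u$ and $e^{-i\pi/3}u$. This proves the claim.

Next, for every edge $f$ of $G$ there is such a flow $\mu^f$ on $G$ with $|\mu^f_f|<m_f$. If $f$ is not a bridge, use a spanning tree avoiding $f$. If $f$ is a bridge with exactly one leg on one of its sides, then $m_f>M$ by stability, and any spanning tree will do. For any other bridge, apply the claim separately on each side that has legs.

The Euclidean scalar products of the external vectors of $\mu^f$ define a point $s^f\in H_\R$. Kirchhoff's flow minimizes the energy, so
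\[
V(\alpha;s^f)\,\leq\,\sum_e\alpha_e\bigl(|\mu^f_e|^2-m_e^2\bigr)\,\leq\,\alpha_f\bigl(|\mu^f_f|^2-m_f^2\bigr).
\]
Since $V$ is affine in $s$, we can take for $s_0$ the average of the points $s^f$.
\end{proof}

\begin{theorem}\label{thm:equal}
Suppose that all legs are stable with mass $M>0$, and that $m_e\geq M$ for all $e$. Let $\Sigma\subset H$ be a singular hypersurface of a regularized integral of $G$. Then its germs at any two points of $H_\R\setminus\Sigma$ are related by continuation along a path in $H$.
\end{theorem}

\begin{proof}
Let $\mathcal O\subset H$ be the open set of points $s$ such that the closure of $-V(\Delta;s)$ misses $(-\infty,0]$. It contains $s_0$. With the principal branch of $F^\kappa=U^\kappa(-V)^\kappa$, the integral \eqref{eq:I} defines a holomorphic function $f$ on $\mathcal O$. It is meromorphic in the exponents, by the sector substitution of Lemma~\ref{lem:gkz}.

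For real $s$ and $\Im\tau>0$, put $s_\tau=s_0+\tau(s-s_0)$. Then
\[
V(s_\tau)\,=\,V(s_0)+\tau\bigl(V(s)-V(s_0)\bigr).
\]
If $|V(s)-V(s_0)|\leq c/(2|\tau|)$, the real part is at most $-c/2$. Otherwise the imaginary part has modulus at least $c\,\Im\tau/(2|\tau|)$. Hence $s_\tau\in\mathcal O$. The sector substitution also shows that $f(s_\tau)$ grows at most like a power of $1/\Im\tau$, locally uniformly in the other variables and away from the poles in the exponents. So it has a distributional boundary value near $\tau=1$, meromorphic in the exponents.

Let $\tau$ approach a positive number. Wherever the limit of $V(s_\tau)$ is positive, we have $V(s)>V(s_0)$, so $F$ approaches the negative axis from below. For exponents with large real parts, the boundary value is therefore $I(s_\tau)$, by dominated convergence. The same then holds for all exponents and all Laurent coefficients.

If $s\notin\Sigma$, uniqueness of boundary values shows that the germ at $s$ agrees with $f$ at $s'_\tau$, for real $s'$ near $s$ and $\tau$ near $1$ in the upper half-plane. For fixed $\tau$ these points fill an open piece of a maximal totally real subspace of $H$, so the two holomorphic germs agree. Moving $\tau$ to $0$ through the upper half-plane connects the germ at $s$ to the germ of $f$ at $s_0$, which does not depend on $s$.
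\end{proof}

\begin{example}[$n=16$]
The point $s_0$ has to depend on the graph. Let all masses be $M$, and consider the one-loop bubbles with eight legs at each vertex. For each of them, $V\leq0$ means that the squared momentum through the bubble is at most $4M^2$. The average of these squared momenta is $\frac{64}{15}M^2$ at every point of $H$. So no point works for all bubbles.
\end{example}

\section{Landau equations at large boost}\label{sec:landau}

From now on the momenta lie in Minkowski space of a fixed dimension $d\geq3$, all $m_e$ and $M_i$ are positive, and all legs are stable.

\subsection{A uniform estimate}

We write the momenta of the two crossed particles as
\begin{equation}\label{eq:kin}
p_1=(z,\ \xi/z,\ a),\qquad p_2=(-z,\ -\xi/z,\ b).
\end{equation}
Let $Q$ be the set of real tuples $q=(a,b,p_3,\dots,p_n)$ satisfying
\begin{equation}\label{eq:Q}
p_j^2=M_j^2\ \ (j\geq3),\qquad \sum_{j\geq3}p_j+(0,0,a+b)=0,\qquad M_1^2+|a|^2=M_2^2+|b|^2=:\xi_0,
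\end{equation}
such that $a+b\neq0$ and no two spectators $p_j$ are proportional. Legs $1$ and $2$ are on shell when $\xi=\xi_0$. A generic physical configuration with leg $1$ incoming, leg $2$ outgoing and $(p_1+p_2)^2<0$ has this form in a suitable frame, with $z>0$.

By \eqref{eq:derivatives},
\begin{equation}\label{eq:dV}
\partial_\xi V=\frac{x_2^+-x_1^+}{z},\qquad d_qV=-2\Bigl(\sum_{j\geq3}x_j\cdot dp_j-x_1^\perp\cdot da-x_2^\perp\cdot db\Bigr).
\end{equation}
This covector is a combination of the differentials of the equations \eqref{eq:Q} exactly when there are a vector $x_0$ and scalars $\ell,\ell_j$ with
\begin{equation}\label{eq:conormal}
x_j=x_0+\ell_jp_j\ \ (j\geq3),\qquad x_1^\perp=x_0^\perp+\ell a,\qquad x_2^\perp=x_0^\perp-\ell b .
\end{equation}
If all the left-hand sides vanish, then so do $x_0,\ell,\ell_j$, because $a+b\neq0$ and $p_3,p_4$ are not proportional. Hence $Q$ is a manifold, and \eqref{eq:conormal} describes its conormal space.

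\begin{proposition}\label{prop:key}
There is a nowhere dense closed semialgebraic set $Q_0\subset Q$ with the following property. For every $q\in Q\setminus Q_0$ there are $\eta,Z>0$ such that
\begin{equation}\label{eq:key}
\sum_e\Bigl|\alpha_e\frac{\partial V}{\partial\alpha_e}\Bigr|\,\geq\,\eta\,|\alpha|
\end{equation}
whenever $z\geq Z$, $0\leq\xi\leq\xi_0$, and $|\arg\alpha_e|\leq\eta$ for all $e$.
\end{proposition}

The proof combines a Sard-type argument, in the spirit of \cite{KOS}, with the space-time picture of Coleman and Norton \cite{CN}. We use repeatedly that a sum of real future-pointing vectors of masses $m_e$ is future-pointing, with mass at least $\sum m_e$.

\begin{proof}
Let $\vartheta(q,z)$ be the infimum of
\[
\sum_e|\alpha_e\,\partial V/\partial\alpha_e|+\max_e|\tan\arg\alpha_e|
\]
over $\xi\in[0,\xi_0]$ and over $\alpha$ with $|\alpha|=1$ and $|\arg\alpha_e|\leq\eta_0$. This function is semialgebraic, so it has a limit as $z\to\infty$. By homogeneity, \eqref{eq:key} holds for some $\eta,Z$ if this limit is positive. Let $Q_0$ be the closure of the set where the limit is zero. We suppose that this semialgebraic set contains a nonempty open set $O\subset Q$, and derive a contradiction in five steps.

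\smallskip
\emph{Step 1: differentiation in $q$.} By semialgebraic choice, there are semialgebraic functions $\alpha(q,z)$ and $\xi(q,z)$ such that, for $q\in O$ and $z\to\infty$,
\begin{equation}\label{eq:limit}
|\alpha|=1,\qquad\arg\alpha_e\to0,\qquad\alpha_e(k_e^2-m_e^2)\to0 .
\end{equation}
Let $W(q,z)$ be the value of $V$ at these points. Then $W\to0$. We apply Puiseux's theorem with parameters \cite{Pawlucki}. After shrinking $O$, each of $\alpha_e,\xi,W$ either vanishes for large $z$, or equals $z^rg(q,z^{-1/N'})$ with $g$ real analytic near $O\times\{0\}$ and $g(q,0)\neq0$. Therefore $d_q\log\alpha_e$ and $d_q\xi$ are bounded, and $d_qW\to0$. Fix $q\in O$. The chain rule and \eqref{eq:limit} give
\begin{equation}\label{eq:sard}
d_qV+\partial_\xi V\,d_q\xi\,\longrightarrow\,0\qquad\text{on }T_qQ .
\end{equation}

\smallskip
\emph{Step 2: the spectator vertices stay bounded.} Normalize $x_3=0$. By \eqref{eq:kirchhoff} and \eqref{eq:sector}, the quantities $k_e^-$, $k_e^\perp$ and $k_e^+/z$ are bounded, with imaginary parts tending to zero. The same follows for $x_v^-$, $x_v^\perp$ and $x_v^+/z$. In particular $\partial_\xi V$ is bounded. By \eqref{eq:sard}, the equations \eqref{eq:conormal} then hold up to bounded errors.

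As $a+b\neq0$, the last two equations show that $\ell$ and $x_0^\perp$ are bounded. Some spectator has $p_j^\perp\neq0$, so its $\ell_j$ is bounded, and hence so is $x_0^-$. Every spectator has $p_j^-\neq0$, so all the $\ell_j$ are bounded. Thus $x_j=x_j-x_3$ is bounded for all $j\geq3$, including its plus component.

We pass to a sequence $z\to\infty$ along which the bounded quantities converge, and denote limits by a bar. By \eqref{eq:limit}, $\sum\bar\alpha_e=1$, and
\begin{equation}\label{eq:onshell}
\bar\alpha_e>0\quad\Longrightarrow\quad k_e^2\to m_e^2 .
\end{equation}

\smallskip
\emph{Step 3: stability of the crossed legs.} Put $\phi_v=\lim x_v^+/z\in\R$. It vanishes at the spectator vertices. We claim that it vanishes everywhere. Suppose that $\max\phi>0$, let $S$ be the set where the maximum is attained, and orient $\partial S$ into $S$. On these edges $\bar\alpha_e>0$ and $\lim k_e^+/z>0$. By \eqref{eq:onshell}, the boosted momenta $(k_e^+/z,\,zk_e^-,\,k_e^\perp)$ converge to real future-pointing vectors of mass $m_e$.

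No spectator is attached to $S$, and the sum of these vectors has positive plus component. By momentum conservation, leg $2$ is attached to $S$ and leg $1$ is not. Consequently
\[
\Bigl(\sum_{e\in\partial S}m_e\Bigr)^2\,\leq\,\bar\xi-|b|^2\,\leq\,M_2^2 ,
\]
which contradicts stability. If $\min\phi<0$, orient the cut outwards and use leg $1$. This proves the claim.

\smallskip
\emph{Step 4: all external lines pass through one point.} By Step~3, $\partial_\xi V\to0$. So $d_qV\to0$ on $T_qQ$, and the limits satisfy \eqref{eq:conormal} exactly.

Let $\iota_e$ be Kirchhoff's unit current from $v_1$ to $v_2$. Then $k_e^+=z\iota_e+O(1)$, so Step~3 gives $\alpha_e\iota_e\to0$. Since $x_2-x_1=\sum\iota_e\alpha_ek_e$, the minus and transverse components of $x_2-x_1$ tend to zero. Hence $\ell=0$. After translating by $-x_0$, we have
\[
\bar x_j=\ell_jp_j\ \ (j\geq3),\qquad \bar x_1^\perp=\bar x_2^\perp=0 .
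\]
Summation by parts shows that $\sum_ip_i^\perp x_i^-$ and $\sum_ip_i^-x_i^\perp$ both equal $-\sum_e\alpha_ek_e^\perp k_e^-$. In the limit, the spectators contribute equally to the two sums, and $p_1^-,p_2^-\to0$. This leaves $(a+b)\,\bar x_1^-=0$. So $\bar x_1^-=\bar x_2^-=0$, and all the numbers $\bar x_v^-$ are real.

\smallskip
\emph{Step 5: stability of the spectators.} We claim that $\bar x_v^-=0$ for all $v$. Suppose that the maximum is positive. Let $K$ be a connected component of the subgraph induced by the vertices where it is attained. It contains neither $v_1$ nor $v_2$. Orient $\partial K$ into $K$. On these edges $\bar\alpha_e>0$ and $\bar k_e^->0$, so by \eqref{eq:onshell} the vectors $k_e$ converge to real future-pointing vectors of mass $m_e$.

Inside $K$, the component $k^+$ is Kirchhoff's flow for bounded sources, so it is bounded. If an edge of $K$ had $\bar\alpha_e>0$, then $\bar k_e^-=0$, and $k_e^2$ would tend to $-|\bar k_e^\perp|^2$, against \eqref{eq:onshell}. Hence $\bar\alpha_e=0$ on $K$, and $x_v-x_{v'}\to0$ for all $v,v'\in K$.

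The momentum entering through $\partial K$ is nonzero, so some spectator $j$ is attached to $K$. A second one, $j'$, would give $\ell_jp_j=\ell_{j'}p_{j'}\neq0$, which is excluded in $Q$. So $j$ is the only leg attached to $K$, and $M_j\geq\sum_{e\in\partial K}m_e$. This contradicts stability. A negative minimum is excluded in the same way, and the claim follows.

In particular $\ell_j=0$, that is, $\bar x_j=0$ for all $j\geq3$. Summation by parts now gives
\[
\sum_e\alpha_ek_e^2\,=\,\xi\,\frac{x_2^+-x_1^+}{z}-\sum_{j\geq3}p_j^-x_j^++\sum_ip_i^\perp\cdot x_i^\perp\,\longrightarrow\,0 .
\]
Since $V\to0$, we obtain $\sum\bar\alpha_em_e^2=0$. This is impossible, because $\sum\bar\alpha_e=1$ and all $m_e>0$.
\end{proof}

\subsection{Analyticity in the external mass}

Fix $q\in Q\setminus Q_0$, and write $y(z,\xi)\in\C^A$ for the point given by \eqref{eq:kin}. It is polynomial in $z^{\pm1}$ and $\xi$. Let $\Xi_\rho$ be the open $\rho$-neighbourhood of $[0,\xi_0]$ in $\C$. The point of the next statement is that $\rho$ does not depend on $z$.

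\begin{corollary}\label{cor:uniform}
There are $\rho,Z>0$ such that $y(z,\xi)\in\cD$ for all real $z\geq Z$ and all $\xi\in\Xi_\rho$.
\end{corollary}

\begin{proof}
Take $\eta\leq\eta_0$ and $Z\geq1$ as in Proposition~\ref{prop:key}. Fix $z\geq Z$ and $\xi_1\in[0,\xi_0]$. Let $\nabla V$ be the vector of holomorphic derivatives with respect to $\theta=\log\alpha$, at $\xi=\xi_1$. Move the cycle $\theta\in\R^E$ along the unit vector field $i\,\overline{\nabla V}/\|\nabla V\|$ for time $\eta/2$. The cycle stays in the region $|\arg\alpha_e|\leq\eta/2$, and each $|\alpha_e|$ changes by a bounded factor. Along the flow, $\Im V$ increases at the rate $\|\nabla V\|\geq\eta|\alpha|/\sqrt E$. So $\Im V\geq0$ throughout, and on the final cycle $\Gamma$ we have $\Im V\geq c|\alpha|$, with $c>0$ independent of $z$ and $\xi_1$.

The function $V$ is affine in $\xi$. By \eqref{eq:sector} and \eqref{eq:dV}, we have $|\partial_\xi V|\leq C|\alpha|$ with $C$ independent of $z$. Put $\rho=c/(2C)$, and let $|\xi-\xi_1|<\rho$. By \eqref{eq:sector} again, a small change of $y$ changes $F_y/U_y$ by a small multiple of $|\alpha|$. Hence, for $y$ near $y(z,\xi)$ and any $\delta\geq0$, the exponential in \eqref{eq:J} at $y-i\delta y_\infty$ is at most $e^{-c|\alpha|/4}$ in modulus on $\Gamma$.

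For fixed $z$, the second derivatives of $V$ in $\theta$ are $O(|\alpha|)$. So the vector field has bounded derivatives, and its flow has bounded Jacobian. The modulus of $\alpha^\nu U_y^{-D/2}$ also changes by a bounded factor along the flow. The integral over $\Gamma$ is therefore holomorphic along the whole ray $\delta\geq0$, for $(\nu,D)\in\cC$. For large $\delta$, the integrand has an integrable majorant during the entire deformation. Stokes' theorem then identifies this integral with $J$. Thus $y(z,\xi)\in\cD$.
\end{proof}

\section{Crossing equation}\label{sec:crossing}

\subsection{Continuation in the boost}

The polynomial $E_A$ may vanish identically on the physical family. We use instead its first nonzero coefficient under a perturbation, an idea familiar from \cite{Klausen,FMT}.

\begin{proposition}\label{prop:hartogs}
There are $Z',\rho'>0$ such that $\tilde J(y(z,\xi)+\sigma)$ extends holomorphically from real $z>Z'$ to a neighbourhood of
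\[
\{\log z\,:\,|z|>Z'\}\times\Xi_{\rho'}\times\{\sigma=0\},\qquad\sigma\in\C^A .
\]
The extension is entire in $(\nu,D)$. For $\sigma=0$ and fixed $\xi,\nu,D$, it grows at most polynomially as $z\to\infty$ in any sector of bounded angle.
\end{proposition}

\begin{proof}
Write $E_A(y(z,\xi)+t\sigma)=t^k\bigl(P(z,\xi,\sigma)+O(t)\bigr)$ with $P\neq0$. Choose $\sigma_0$ with $P(\cdot,\cdot,\sigma_0)\neq0$, and let $P_\infty(\xi)$ be the leading coefficient of this Laurent polynomial in $z$. Choose $\rho'<\rho$ so that $P_\infty$ has no zero on $\partial\Xi_{\rho'}$. Then there are $Z'\geq Z$ and a thin annulus $Y$ around $\partial\Xi_{\rho'}$, with closure in $\Xi_\rho$, such that $P(z,\xi,\sigma_0)\neq0$ for $|z|\geq Z'$ and $\xi\in\overline Y$.

Let $\Omega$ be a bounded convex open subset of the half-plane $\Re\log z>\log Z'$ that meets the real axis. By compactness, there are $t_0>0$ and a ball $B$ around $\sigma_0$ such that $E_A(y(z,\xi)+t\sigma)\neq0$ on
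\begin{equation}\label{eq:figure}
\Omega\times Y\times\{0<|t|<2t_0\}\times B .
\end{equation}
After shrinking $t_0$, Corollary~\ref{cor:uniform} gives a small disc $\Omega_0\subset\Omega$ such that, for exponents in $\cC$, the function $f=\tilde J(y(z,\xi)+t\sigma)$ is holomorphic on
\[
\Omega_0\times(\Xi_{\rho'}\cup Y)\times\{|t|<2t_0\}\times B .
\]
Replacing $\Omega$ by $\Omega_0$ in \eqref{eq:figure} does not change the fundamental group. By Lemma~\ref{lem:gkz}, $f$ therefore continues to a single-valued function on \eqref{eq:figure}, entire in $(\nu,D)$. Its Cauchy integral over $\partial\Xi_{\rho'}\times\{|t|=t_0\}$ is holomorphic on $\Omega\times\Xi_{\rho'}\times\{|t|<t_0\}\times B$, and agrees with $f$ over $\Omega_0$.

Expand this integral as $\sum t^jf_j(z,\xi,\sigma)$. Over $\Omega_0$ and $\cC$, the function $f_j$ is a homogeneous polynomial of degree $j$ in $\sigma$. By the identity theorem, this is true everywhere. Cauchy's inequalities bound $f_j$ by a multiple of $t_0^{-j}$ on a smaller ball. If a ball is dilated by a factor $R\geq1$, the supremum of a polynomial of degree $j$ grows at most by $R^j$. Hence $|f_j|\leq C_1(C_2\|\sigma\|)^j$ for all $\sigma$. Here $C_1$ is locally bounded in $(z,\xi,\nu,D)$, and $C_2$ depends only on $t_0$ and $B$. So $\sum f_j$ converges near $\sigma=0$. Exhausting the half-plane by such sets $\Omega$ gives the extension $\mathcal F(z,\xi,\sigma)$. By the identity theorem, it agrees with $\tilde J$ at all real $z>Z'$.

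For the growth estimate, fix $\xi$ and a vector $\sigma$ with $E_A(\sigma)\neq0$. Consider the lowest power of $t$ in $E_A(y(z,\xi)+t\sigma)$. For a large integer $r$, it shows that $E_A(y(z,\xi)+\tau z^{-r}\sigma)\neq0$ when $0<|\tau|<2$ and $|z|$ is large. So $\mathcal F(z,\xi,\tau z^{-r}\sigma)$, defined at first for small $\tau$, extends to $|\tau|<2$. For $\tau\neq0$ it is a component of a flat section of the pulled-back $A$-hypergeometric connection. This connection has regular singularities, because $A$ is homogeneous \cite{Hotta}. Its flat sections have moderate growth in sectors \cite{Deligne}, uniformly on $|\tau|=1$. The maximum principle in $\tau$ completes the proof.
\end{proof}

\subsection{The result of the continuation}

Assume that $\Re\nu_e>d/2$ for all $e$, so that $(\nu,d)\in\cC$. The Appendix defines two tempered distributions of the external momenta: the time-ordered integral $\cM$ of $G$, and a sum $\cN$ of cut diagrams of $G$. They are the contributions of $G$ to $\langle\mathrm{out}|b_2a_1^\dagger|\mathrm{in}\rangle$ for $z>0$, and to $\langle\mathrm{out}|a_1b_2^\dagger|\mathrm{in}\rangle$ for $z<0$.

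\begin{theorem}\label{thm:crossing}
Let $G$ have massive edges and stable massive legs, and let $q\in Q\setminus Q_0$. Consider the on-shell momenta \eqref{eq:kin} with $\xi=\xi_0$. There is $Z'>0$, independent of $\nu$, such that the following hold.
\begin{enumerate}
\item[(i)] The distribution $\cM$ is real analytic at these momenta for $z>Z'$. Its germ continues along every path in $|z|>Z'$, with polynomial growth in sectors.
\item[(ii)] The distribution $\cN$ is real analytic at these momenta for $z<-Z'$. The continuation of $\cM$ through the upper half-plane equals $-\cN$.
\end{enumerate}
\end{theorem}

\begin{proof}
Near a real point $p$ with $y(p)\in\cD$, formula \eqref{eq:schwinger} gives $\cM=C(\nu)J(y(p);\nu,d)$. Use $p_1^+$, $p_1^-$ and $\hat q=(p_1^\perp,p_3,\dots,p_n)$ as coordinates on the space of all momenta, on shell or not. Substitute
\[
z=p_1^+,\qquad\xi=p_1^+p_1^-,\qquad\sigma=y(p)-y(z,\xi)
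\]
in Proposition~\ref{prop:hartogs}. We obtain a holomorphic extension $f$ of $\cM$ to a neighbourhood of the set where $|z|>Z'$, $\xi\in\Xi_{\rho'}$, and $\hat q$ has the value given by $q$. This proves (i).

Enlarge $Z'$ so that $Z'>\sum_{j\geq3}|p_j^+|$. By Lemma~\ref{lem:cuts}(a), $-\cN$ is the boundary value of a function $\mathcal R$ that is holomorphic for $\Im p_1^\pm>0$, with values in distributions of $\hat q$. By Lemma~\ref{lem:cuts}(b), $-\cN=\cM$ near our momenta when $z>Z'$.

The tube $\Im p_1^\pm>0$ contains the set
\[
\mathcal W\,=\,\{(z,\xi)\,:\,|z|>Z',\ \Im z>0,\ \xi\in\Xi_{\rho'},\ \Im(\xi/z)>0\}.
\]
Its fibres over $z$ are convex, and they are nonempty because $0\in\Xi_{\rho'}$. So $\mathcal W$ is connected. Given $z_0>Z'$, there is a path from $(z_0,\xi_0)$ to $(-z_0,\xi_0)$ whose interior lies in $\mathcal W$. By compactness, $f$ is holomorphic along this path for all $\hat q$ in a fixed real neighbourhood of the given value.

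Pair $f$ and $\mathcal R$ with a test function supported in this neighbourhood. Near the initial point, the two resulting functions of $p_1^\pm$ have the same boundary value, so they agree in the tube. They then agree along the path, and hence in the tube near the final point. Taking boundary values there gives $f=-\cN$. Since $f$ is single-valued on $\{\log z:|z|>Z'\}\times\Xi_{\rho'}$, this germ is also the one reached along the on-shell arc $\xi=\xi_0$. This proves (ii).
\end{proof}

\begin{corollary}
Let $Z_1>Z'$, and let $r$ be a large integer. For $|z|>Z_1$ and $\Im z>0$, the on-shell continuation satisfies the dispersion relation
\[
\frac{2\pi i\,f(z)}{z^r}\,=\,\int_{Z_1}^{\infty}\frac{\cM(u)\,du}{u^r(u-z)}-\int_{-\infty}^{-Z_1}\frac{\cN(u)\,du}{u^r(u-z)}+\int_{\gamma}\frac{f(u)\,du}{u^r(u-z)},
\]
where $\gamma$ is the upper semicircle from $-Z_1$ to $Z_1$.
\end{corollary}

\begin{proof}
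Apply Cauchy's formula. The arc at infinity does not contribute, by (i).
\end{proof}

\begin{remark}
By Proposition~\ref{prop:hartogs}, $f$ is meromorphic in $(\nu,D)$ on a fixed domain. So (i) holds for its Laurent coefficients at physical exponents, and (ii) holds there when both sides are regularized by continuation in $\nu$. The radius $Z'$ and the set $Q_0$ depend on the graph. The union of the sets $Q_0$ over all graphs of a theory has measure zero.
\end{remark}

\begin{example}[$n=5$, $E=1$]
Attach legs $1,3$ to one end of an edge and legs $2,4,5$ to the other, and put $s=(p_1+p_3)^2$. Then $\cM=-i(m^2-s-i0)^{-\nu}$. If leg $3$ is outgoing, then $s\sim zp_3^-$ passes from $-\infty$ to $+\infty$ through the \emph{lower} half-plane. The continuation is $-i(m^2-s+i0)^{-\nu}$. In $\cN$, the colourings with different colours at the two ends vanish for $z\ll0$, since $p_1+p_3$ has negative energy. The remaining colouring gives the anti-time-ordered propagator $i(m^2-s+i0)^{-\nu}$, in agreement with (ii).
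\end{example}

\appendix
\section{Cut diagrams in position space}

For $\Re\nu_e>d/2$, the Euclidean propagator of the edge $e$ is the following function of the squared distance $u$:
\[
g_e(u)\,=\,\frac{2^{1-\nu_e}}{(2\pi)^{d/2}\Gamma(\nu_e)}\Bigl(\frac{\sqrt u}{m_e}\Bigr)^{\nu_e-d/2}K_{\nu_e-d/2}\bigl(m_e\sqrt u\bigr).
\]
It is holomorphic off $(-\infty,0]$, continuous up to both sides of the cut, and of polynomial growth. The Wightman function $W_e(x)=g_e(-x^2+i0\,x^0)$ is therefore continuous. It is the boundary value of a function holomorphic for $-\Im x$ in the forward cone, so it carries only momenta in the closed forward cone. The Feynman propagator $g_e(-x^2+i0)$ equals $W_e(x)$ for $x^0>0$. The anti-time-ordered propagator $g_e(-x^2-i0)$ equals $W_e(-x)$ for $x^0>0$.

A \emph{colouring} $\mathsf c$ assigns $1$, $2$ or $3$ to each vertex. To an edge joining $v$ and $v'$ we attach
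\begin{itemize}
\item the Feynman propagator, if $\mathsf c(v)=\mathsf c(v')\in\{1,3\}$;
\item the anti-time-ordered propagator, if $\mathsf c(v)=\mathsf c(v')=2$;
\item $W_e(x_v-x_{v'})$, if $\mathsf c(v)>\mathsf c(v')$.
\end{itemize}
Let $\Pi_{\mathsf c}$ be the product of these functions, with a factor $-1$ for each vertex of colour $2$. Let $\Pi$ be the product of all Feynman propagators. Let $\Pi_{ij}$ be the sum of the $\Pi_{\mathsf c}$ with $\mathsf c(v_1)=i$ and $\mathsf c(v_2)=j$. A hat denotes integration against $e^{-i\sum p_i\cdot x_i}$ over all vertices other than $v_2$, which is placed at the origin. We define
\[
\cM=\widehat\Pi,\qquad\cN=\widehat\Pi_{12}+\widehat\Pi_{13}+\widehat\Pi_{22}+\widehat\Pi_{23}.
\]
To compare with \eqref{eq:conj}, write the crossed observable as a matrix element of $S\,a_1S^\dagger a_2^\dagger\,S$ between the spectators. The colours $1,2,3$ label the three scattering operators from right to left. Leg $1$ attaches to a factor on the right of $a_1$, leg $2$ attaches to a factor on the left of $a_2^\dagger$, and the spectators attach anywhere.

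Replace $m_e^2$ by $m_e^2-i\delta$. Each Feynman propagator is then an absolutely convergent integral over $\alpha_e>0$ of a multiple of $\alpha_e^{\nu_e-1-d/2}e^{-ix^2/4\alpha_e-i\alpha_e(m_e^2-i\delta)}$. Performing the Gaussian integrals over the vertices gives the usual formula
\begin{equation}\label{eq:schwinger}
\cM\,=\,C(\nu)\lim_{\delta\downarrow0}J\bigl(y(p)-i\delta y_\infty;\nu,d\bigr)
\end{equation}
in the sense of distributions, where $C(\nu)$ is a constant multiple of $\prod_ee^{i\pi\nu_e/2}/\Gamma(\nu_e)$.

The following lemma is the diagrammatic form of the operator identities in \cite[Section~2.2]{CGHM}. Its proof is Veltman's largest-time argument \cite{Veltman}.

\begin{lemma}\label{lem:cuts}
\begin{enumerate}
\item[(a)] The sum $\Pi_{12}+\Pi_{13}+\Pi_{22}+\Pi_{23}$ vanishes unless $x_2-x_1$ lies in the closed forward cone.
\item[(b)] We have $\cM=-\cN$ in the region $p_1^+>\sum_{j\geq3}|p_j^+|$.
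\end{enumerate}
\end{lemma}

\begin{proof}
By continuity, we may assume that the vertices have distinct times. Changing the colour of the latest vertex from $1$ to $2$ changes only the sign of $\Pi_{\mathsf c}$. If this vertex has colour $3$, its edges contribute Feynman propagators, whatever the other colours are. In a sum over colourings, we can therefore remove the vertices one at a time, starting with the latest. The colours $1$ and $2$ cancel whenever both are allowed.

For (a), Lorentz invariance lets us assume that $v_1$ is later than $v_2$. The procedure then reaches $v_1$ before $v_2$. Only the colours $1$ and $2$ are allowed there, so the sum is zero.

For (b), the same procedure gives $\sum_{i,j}\Pi_{ij}=\Pi$ and $\Pi_{33}=\Pi$. Starting instead with the earliest vertex, where the colours $2$ and $3$ cancel, gives $\Pi_{11}=\Pi$. Hence
\[
\cM+\cN\,=\,-\sum_{i>j}\widehat\Pi_{ij}.
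\]
Consider a colouring in the last sum, and let $S$ be the set of vertices of colour at most $j$. It contains $v_2$ but not $v_1$. Every edge of $\partial S$ carries a Wightman function with its lower colour in $S$. So $\widehat\Pi_{\mathsf c}$ is supported where the total external momentum entering $S$ lies in the closed forward cone. The plus component of this momentum is at most $-p_1^++\sum_{j\geq3}|p_j^+|$, which is negative in the stated region.
\end{proof}

\end{document}
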